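# Counting number fields with a logarithmic exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a number field has $O(X^{\frac32\log_3 n+3})$ extensions of degree $n$ and discriminant at most $X$. The best previous exponent, due to Lemke Oliver and Thorne, has order $(\log n)^2$. For extensions with Galois group $G\le S_n$ we obtain the exponent $O(1+\frac1n\log|G|)$. This proves the uniform exponent conjecture for all primitive groups other than $A_n$ and $S_n$, and for every class of groups whose alternating composition factors are bounded.

## 1. Introduction

Fix a number field $k\subset\overline{\mathbb Q}$ of degree $d$. Let $F_{k,n}(X)$ be the number of extensions $K/k$ of degree $n\geq2$ in $\overline{\mathbb Q}$ with $|\operatorname{Disc}K|\le X$. For a transitive group $G\le S_n$, let $F_k(G;X)$ count those whose normal closure has Galois group $G$, as a permutation group. Implied constants may depend on $k$, $n$ and $\varepsilon$.

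### Previous results

The conjecture usually attributed to Linnik predicts that $F_{k,n}(X)\sim c_{k,n}X$. It is known for $n\le5$; see [DH, B, BSW1] and the references there. The proofs rest on parametrizations of rings of small rank, and the conjecture is the stated motivation for O'Dorney's parametrization of quintic rings over Dedekind domains [OD]. No comparable parametrization is known for $n\ge6$.

For general $n$, Schmidt [Sc] proved $F_{k,n}(X)\ll X^{(n+2)/4}$. For large $n$ the exponent was then lowered as follows.

| Authors | Exponent of $X$ |
|---|---|
| Ellenberg–Venkatesh [EV] | $\exp(O(\sqrt{\log n}))$ |
| Couveignes [C], $k=\mathbb Q$ | $O((\log n)^3)$ |
| Lemke Oliver–Thorne [LOT], $k=\mathbb Q$ | $1.564(\log n)^2$ |
| Lemke Oliver [LO] | $1.487(\log n)^2$ |

The constant in [LOT] tends to about $0.52$ as $n\to\infty$, and [LO] contains refinements for intermediate degrees. For $k=\mathbb Q$ and $6\le n\le22$, the best exponent is due to Bhargava, Shankar and Wang [BSW2] (see also [A+]). It is slightly larger than $\frac{n+2}4-\frac1{2n-2}$.

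The *uniform exponent conjecture* [LO] asks for an exponent independent of $n$. Lemke Oliver proved it for solvable groups, with exponent $14$, and for groups whose alternating composition factors have bounded degree and whose classical composition factors have bounded rank. For primitive groups other than $A_n$ and $S_n$ he obtained the exponent $O(\log n)$.

### New results

**Theorem 1.** *For every number field $k$ and every $n\ge2$,*
$$F_{k,n}(X)\ll X^{\frac32\log_3 n+3}.$$
*More precisely, if $h\ge1$ is an integer with $n\le 10\cdot3^{h-1}$, then $F_{k,n}(X)\ll X^{3+3h/2+\varepsilon}$.*

Here $\frac32\log_3n<1.366\log n$. For $n=810$ the exponent is $10.5+\varepsilon$, whereas $1.487(\log n)^2>66$.

The *distinguishing number* $D(G)$ of $G\le S_n$ is the least number of colours in a colouring of $\{1,\dots,n\}$ that is preserved by no nonidentity element of $G$.

**Theorem 2.** *Let $G\le S_n$ be transitive, and let $a_1,\dots,a_r\ge2$ be integers with $a_1\cdots a_r\ge D(G)$. Then*
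$$F_k(G;X)\ll X^{(a_1-\frac12)+\dots+(a_r-\frac12)}.$$
*In particular, $F_k(G;X)\ll X^{\theta}$ with:*

1. *$\theta=10+\frac{3}{2n}\log_2|G|$ for every $G$;*
2. *$\theta=3$ if $G$ is primitive and does not contain $A_n$, and $\theta=\frac32$ if moreover $n>32$;*
3. *$\theta=4$ if $G$ is solvable;*
4. *$\theta=10+\frac32\log_2 s$ if $s\ge4$ and $G$ has no alternating composition factor of degree greater than $s$.*

The method also gives new bounds in small degree.

**Theorem 3.** *For $n\ge8$ we have $F_{\mathbb Q,n}(X)\ll X^{\theta_n+\varepsilon}$, where*
$$\theta_n=\frac{n(n-1)(n+2)}{4(n-1)(n-2)+4\lfloor n^2/4\rfloor}<\frac{n+2}4-\frac1{2n-2}.$$

This improves on [BSW2] for every $n\ge8$. We obtain no improvement for $n=6,7$, and we do not prove the uniform exponent conjecture for $A_n$ and $S_n$. The classification of finite simple groups enters only through the group theory cited for items 1, 2 and 4 of Theorem 2.

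### The method

As in [EV, C, LOT], we choose $r$ small integers of $K$. Their conjugates form a point $P\in(\mathbb A^n)^r$ at which invariant polynomials take values in $\mathcal O_k$. In [LOT], the point is recovered from about $rn$ invariants of degree about $\log n$, with $r$ also about $\log n$. The two logarithms multiply.

We remove the first logarithm. Consider a special point $P$ made of $r$ colourings, each with values in $\{0,1,2\}$, whose common stabilizer is trivial. The cubics $x_i(x_i-1)(x_i-2)$ are local coordinates at $P$, and they vanish on its whole orbit. Consequently invariants of degree $3M+O_n(1)$ realize all jets of order $M$ at $P$. For each $M$ this is an open condition, so it also holds at a general point. The determinant method then shows that a general integral point of size $T$ is determined, up to boundedly many choices, by $rn$ congruences to a modulus of size $T^{3+\varepsilon}$.

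The determinant method is due to Bombieri and Pila [BP]. We use Heath-Brown's $p$-adic form [HB], with local algebra in the spirit of Salberger [Sa]. The jet condition is modelled on the description of Seshadri constants by separation of jets [La, §5.1]; see [Li] for another link between local positivity and the determinant method. We prove everything we need from these methods directly.

## 2. Good points

Let a finite group $G$ permute variables $x_1,\dots,x_m$. Give $x_i$ a real degree $t_i>0$, constant on $G$-orbits. Write $\deg f$ for the largest weighted degree of a monomial in $f$. An *orbit sum* is the sum of the monomials in one $G$-orbit. Over any field, an invariant $f$ is a linear combination of orbit sums of degree at most $\deg f$.

Let $\Omega$ be an algebraically closed field and $P\in\Omega^m$. Write $\mathcal O_P$ for the completed local ring at $P$ and $\mathfrak m_P$ for its maximal ideal. Let $z=(z_1,\dots,z_m)$ be local coordinates, so that $\mathcal O_P=\Omega[[z]]$, and let $w\in\mathbb R_{>0}^m$. For $v\in\mathcal O_P$, let $\operatorname{ord}_w v$ be the least weight $w\cdot e$ of a monomial $z^e$ occurring in $v$. We write $|e|=\sum e_i$.

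For an ideal $J\subseteq\mathcal O_P$ of finite colength $\ell$, define
$$\delta(J)=\min\sum_{i=1}^{\ell}\deg f_i,\qquad \omega(J)=\max\sum_{i=1}^{\ell}\operatorname{ord}_w v_i .$$
The minimum is over $G$-invariant polynomials $f_i$ forming a basis of $\mathcal O_P/J$; it is $\infty$ if there is no such basis. The maximum is over all elements $v_i\in\mathcal O_P$ forming a basis of $\mathcal O_P/J$.

By multilinearity of the determinant, the minimum, if finite, is attained by orbit sums, and the maximum is attained by monomials in $z$. Note that $J\supseteq\mathfrak m_P^\ell$.

**Definition.** Let $c\ge0$, and let $N\ge2$ be an integer. The pair $(z,w)$ is *$(c,N)$-good at $P$* if
$$\delta(J)\le\omega(J)+c\ell\qquad\text{for every ideal $J$ of colength }\ell\le N.$$
A point $P\in\overline{\mathbb Q}^m$ is *$(W,c,N)$-good for $G$* if its stabilizer in $G$ is trivial and some pair $(z,w)$ with $\sum w_i\le W$ is $(c,N)$-good at $P$.

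Goodness of $(z,w)$ depends only on $z$ modulo $\mathfrak m_P^N$, and it persists when the $w_i$ are increased. We allow $m=0$: the unique point is then $(0,0,N)$-good for the trivial group.

Let $g_1,\dots,g_M$ be the orbit sums of ordinary degree at most $N|G|$. With new variables $u=(u_{ij})$, put
$$\varphi_i(x,u)=\sum_{j=1}^M u_{ij}g_j(x)\qquad(1\le i\le m).$$

**Lemma 4 (openness).** *Fix $w,c,N$. There are finitely many polynomials $\Delta_\nu\in\mathbb Z[x,u]$ with the following properties.*

*(a) Let $(P,u)$ be a point over an algebraically closed field of any characteristic, and put $z=\varphi(x,u)-\varphi(P,u)$. Then some $\Delta_\nu(P,u)$ is nonzero if and only if $z$ is a system of local coordinates and $(z,w)$ is $(c,N)$-good at $P$.*

*(b) Suppose that $P\in\overline{\mathbb Q}^m$ has trivial stabilizer and that $(z,w)$ is $(c,N)$-good at $P$ for some $z$. Then some $\Delta_\nu(P,u)$ is a nonzero polynomial in $u$.*

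*Consequently the $(W,c,N)$-good points form a Zariski open subset of $\overline{\mathbb Q}^m$.*

*Proof.* (a) Let $S\subseteq\operatorname{Spec}\mathbb Z[x,u]$ be the open set where $\det(\partial\varphi_i/\partial x_j)\neq0$. For $\ell\le N$, let $H_\ell$ be the scheme of ideals of colength $\ell$ in $\mathbb Z[y_1,\dots,y_m]/(y)^N$. It is closed in a Grassmannian, hence proper over $\mathbb Z$. Under the substitution $x=P+y$, its geometric points are the ideals of colength $\ell$ in $\mathcal O_P$.

Each orbit sum and each monomial $z^e$ defines a section of the universal rank $\ell$ quotient bundle on $S\times H_\ell$. The condition that $\ell$ given sections form a basis is open. The inequality $\delta(J)\le\omega(J)+c\ell$ holds exactly when there are a basis of orbit sums $f_i$ and a basis of monomials $z^{e_i}$ with
$$\sum\deg f_i\le\sum w\cdot e_i+c\ell .$$
It therefore defines an open subset of $S\times H_\ell$. By properness, the complement has closed image in $S$. Remove these images for all $\ell\le N$. What remains is open in $\operatorname{Spec}\mathbb Z[x,u]$, and we take the $\Delta_\nu$ to generate the ideal of its complement.

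(b) Choose a product $q$ of $|G|-1$ linear polynomials that is nonzero at $P$ and vanishes at the other points of $GP$. Given $v\in\mathcal O_P$, choose a polynomial $v'$ of ordinary degree less than $N$ with $q^Nv'\equiv v\pmod{\mathfrak m_P^N}$. The invariant $\sum_{\sigma\in G}\sigma(q^Nv')$ has ordinary degree at most $N|G|$ and is congruent to $v$ modulo $\mathfrak m_P^N$.

Thus we can choose $u$ so that $\varphi_i(x,u)\equiv z_i\pmod{\mathfrak m_P^N}$ for all $i$. Now apply (a).

For the last assertion, note that having trivial stabilizer is an open condition. So is the nonvanishing of some $\Delta_\nu(P,u)$ as a polynomial in $u$. Take the union over all $w$ with $\sum w_i\le W$. ∎

## 3. Counting good points

Write $\|\alpha\|$ for the largest absolute value of a conjugate of $\alpha\in\overline{\mathbb Q}$ over $\mathbb Q$. Call $P\in\overline{\mathbb Q}^m$ *admissible* if its coordinates are algebraic integers and all its conjugates over $k$ lie in $GP$. Orbit sums take values in $\mathcal O_k$ at such a point, and its coordinates generate a field of degree at most $d|G|$ over $\mathbb Q$.

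**Proposition 5.** *Fix $G$, $m\geq1$, the degrees $t_i$, and numbers $W,c\geq0$ and $\varepsilon>0$. There is an $N$ such that the number of admissible $(W,c,N)$-good points with*
$$\|P_i\|^d\le X^{t_i}\qquad(1\le i\le m)$$
*is $O(X^{W+\varepsilon})$. The implied constant depends on $k$ and the fixed data.*

*Proof.* Put $\eta=\varepsilon/(2m+1)$. Choose $N\geq2$ so large that any $N$ distinct vectors $e_1,\dots,e_N\in\mathbb Z_{\ge0}^m$ satisfy
$$\eta\sum_{i=1}^N|e_i|\ge(c+1)N. \tag{1}$$
Round the weights up to multiples of $\eta$. This leaves finitely many weight vectors, so we may fix one vector $w$, with $\sum w_i\le W+m\eta$. Let $\Delta_\nu$ be as in Lemma 4. We may assume that $X$ is large.

**Step 1: division into classes.** Let $P$ be one of the points being counted. By Lemma 4(b), there are an index $\nu$ and an integer vector $u$ of size $O(1)$ with $\Delta_\nu(P,u)\ne0$. The norm of this algebraic integer is a nonzero rational integer of size $X^{O(1)}$. By Chebyshev's estimate, some prime $p\ll\log X$ does not divide it.

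For each $p$, fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$. It determines a prime $\mathfrak p$ of $k$ and a reduction $\bar P\in\overline{\mathbb F}_p^m$, and $\Delta_\nu(\bar P,u)\ne0$. The coordinates of $\bar P$ have bounded degree over $\mathbb F_p$, so there are $p^{O(1)}$ possibilities for $\bar P$.

Let $\rho_i$ be the least integer with $(\operatorname{Nm}\mathfrak p)^{\rho_i}\ge X^{w_i+\eta}$. Classify the points by the data
$$u,\qquad p,\qquad \bar P,\qquad \varphi_i(P,u)\bmod\mathfrak p^{\rho_i}\quad(1\le i\le m).$$
The number of classes is $\ll(\log X)^{O(1)}X^{W+2m\eta}\ll X^{W+\varepsilon}$. It remains to show that no class contains $N$ distinct points $P^{(1)},\dots,P^{(N)}$. Suppose that one does.

**Step 2: a nonzero determinant.** Take a finite extension of $\mathbb Q_p$ containing $k$ and the coordinates of these points. Let $R$ be the valuation ring of its maximal unramified extension. This is a discrete valuation ring with residue field $\overline{\mathbb F}_p$; let $\pi$ be a uniformizer.

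Let $A\subseteq R^N$ be the image of $R[x]$ under evaluation at the $N$ points. Since the points are distinct, $A$ is free of rank $N$. The relations $\prod_s(x_i-P^{(s)}_i)=0$ in $A$ give $(x_i-\bar P_i)^N=0$ in $A/\pi A$. Hence
$$A/\pi A=\mathcal O_{\bar P}/J$$
for an ideal $J$ of colength $N$.

Put $z_i=\varphi_i(x,u)-\varphi_i(P^{(1)},u)\in R[x]$. By Lemma 4(a), there are orbit sums $f_1,\dots,f_N$ and monomials $z^{e_1},\dots,z^{e_N}$, each family a basis of $A/\pi A$, such that
$$\sum\deg f_i\le\sum w\cdot e_i+cN. \tag{2}$$
By Nakayama's lemma, both families are $R$-bases of $A$. Therefore
$$\Theta=\det\big(f_i(P^{(s)})\big)_{i,s}\in\mathcal O_k$$
is nonzero, and it equals $\det\big(z^{e_i}(P^{(s)})\big)_{i,s}$ up to a unit of $R$.

**Step 3: comparison of sizes.** Since the points lie in one class, $z_i(P^{(s)})\in\mathfrak p^{\rho_i}$ for all $i$ and $s$. Thus $\mathfrak p^{\sum\rho\cdot e_i}$ divides $\Theta$. By (1),
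$$|\operatorname{Nm}_{k/\mathbb Q}\Theta|\ge X^{\sum w\cdot e_i+\eta\sum|e_i|}\ge X^{\sum w\cdot e_i+(c+1)N}.$$
On the other hand, $\|f_i(P^{(s)})\|\le|G|X^{(\deg f_i)/d}$. Expanding the determinant and using (2) gives
$$|\operatorname{Nm}_{k/\mathbb Q}\Theta|\le(N!\,|G|^N)^d\,X^{\sum w\cdot e_i+cN}.$$
These two bounds are incompatible for large $X$. ∎

## 4. Constructing good points

In this section we work over $\overline{\mathbb Q}$. Proposition 5 chooses $N$ after $c$, so it is essential that the constants $c$ below do not depend on $N$.

For $1\le a\le n$, put
$$\kappa(n,a)=1+2+\dots+a+a(n-a)=an-\binom a2 .$$

**Lemma 6 (colouring).** *Let $G$ permute variables $x_1,\dots,x_n$, all of degree $t$, and also a second set of variables $y$. Let $\tau$ be the largest degree of a variable. Suppose that $P'\in\overline{\mathbb Q}^n$ has exactly $a$ distinct entries, and let $H\le G$ be its stabilizer. If a point $P''$ in the $y$-space is $(W,c,N)$-good for $H$, then $P=(P',P'')$ is*
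$$\big(W+\kappa(n,a)t,\ c+|G|\tau,\ N\big)\text{-good for }G.$$

*Proof.* The stabilizer of $P$ is trivial.

**Coordinates.** Regard $P'$ as a colouring of $\{1,\dots,n\}$. Let $\psi$ be the monic polynomial of degree $a$ whose roots are the entries of $P'$. Choose an index $i_B$ in each colour class $B$. Let $z_1,\dots,z_n$ be the polynomials
$$\sum_i x_i^s-\sum_i(P_i')^s\quad(1\le s\le a),\qquad\qquad \psi(x_i)-\psi(x_{i_B})\quad(i\in B\setminus\{i_B\}).$$
At $P'$, the differentials of the first family span the same space as the forms $\sum_{i\in B}dx_i$, by Vandermonde's determinant. The differentials of the second family are nonzero multiples of $dx_i-dx_{i_B}$. So $z$ is a system of local coordinates at $P'$.

Put $w_i=\deg z_i$. Then $\sum w_i=\kappa(n,a)t$, and the following hold.

- Every $z_i$ vanishes on the whole orbit $GP'$.
- Every element of $H$ maps $z_i$ to a linear combination of coordinates $z_j$ of the same weight.

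Let $(z'',w'')$ be a pair witnessing the goodness of $P''$. At $P$ we use the coordinates $(z,z'')$ and the weights $(w,w'')$. Write $\operatorname{ord}$ for the resulting order, and put $I=(z_1,\dots,z_n)\mathcal O_P$. Thus $\mathcal O_P/I=\mathcal O_{P''}$.

**Invariants.** Choose $q'(x)$ equal to $1$ at $P'$ and to $0$ on the rest of $GP'$. Choose $q''(y)$ equal to $1$ at $P''$ and to $0$ on the rest of $HP''$. Taking products of linear polynomials, we can arrange that $q=q'q''$ has $\deg q\le|G|\tau$. For $e\in\mathbb Z_{\geq0}^n$, define
$$Z_e=\sum_{\sigma\in H}\sigma(qz^e).$$
Then $\operatorname{ord}Z_e\ge w\cdot e$ and $Z_e\equiv z^e\pmod{\mathfrak m_PI^{|e|}}$. By Nakayama's lemma, the $Z_e$ with $|e|=j$ generate $I^j$.

For an $H$-invariant polynomial $g(y)$, define the $G$-invariant polynomial
$$\Phi_{e,g}=\sum_{\sigma\in G}\sigma(qz^eg).$$
If $\sigma\notin H$, then $\sigma(q')$ and all the $\sigma(z_i)$ are polynomials in $x$ that vanish at $P'$, so they lie in $I$. Hence
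$$\Phi_{e,g}\equiv Z_eg\pmod{I^{|e|+1}},\qquad \deg\Phi_{e,g}\le|G|\tau+w\cdot e+\deg g. \tag{3}$$

**Filtration.** Let $A=\mathcal O_P/J$ have dimension $\ell\le N$. Enumerate $\mathbb Z_{\ge0}^n$ as $e_1,e_2,\dots$ with $|e_\nu|$ nondecreasing. Let $A_\nu$ be the ideal of $A$ generated by the $Z_{e_\mu}$ with $\mu\ge\nu$. Then $A_1=A$ and
$$I^{|e_\nu|+1}A\subseteq A_{\nu+1}\subseteq A_\nu\subseteq I^{|e_\nu|}A .$$
So the filtration reaches zero, and $A_\nu/A_{\nu+1}$ is killed by $I$ and generated by $Z_{e_\nu}$. This quotient is therefore isomorphic to $\mathcal O_{P''}/J_\nu$ for an ideal $J_\nu$ of some colength $\ell_\nu$, with $\sum\ell_\nu=\ell$.

Since $P''$ is good, $\mathcal O_{P''}/J_\nu$ has a basis of $H$-invariants $g_{\nu i}$ and a basis $v_{\nu i}$ with
$$\sum_i\deg g_{\nu i}\le\sum_i\operatorname{ord}v_{\nu i}+c\ell_\nu .$$
The elements $Z_{e_\nu}v_{\nu i}$ form a basis of $A$. By (3), so do the invariants $\Phi_{e_\nu,g_{\nu i}}$. Consequently
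$$\delta(J)\le\sum_{\nu,i}\big(w\cdot e_\nu+\operatorname{ord}v_{\nu i}\big)+(c+|G|\tau)\ell\le\omega(J)+(c+|G|\tau)\ell. \qquad ∎$$

**Lemma 7 (products).** *Let $G_1$ and $G_2$ permute disjoint sets of variables. If $P_i$ is $(W_i,c_i,N)$-good for $G_i$ for $i=1,2$, then $P=(P_1,P_2)$ is $(W_1+W_2,c_1+c_2,N)$-good for $G_1\times G_2$.*

*Proof.* The stabilizer is trivial. At $P$ use the union of the two good systems of coordinates and weights, and write $(z,w)$ for the one at $P_1$. Let $A=\mathcal O_P/J$ have dimension $\ell\le N$.

Enumerate the monomials $z^{e_1},z^{e_2},\dots$ in order of nondecreasing weight. Let $A_\nu\subseteq A$ be the ideal generated by the $z^{e_\mu}$ with $\mu\ge\nu$. Each quotient $A_\nu/A_{\nu+1}$ is a cyclic $\mathcal O_{P_2}$-module generated by $z^{e_\nu}$. Let $\ell_\nu$ be its dimension, and put $S=\sum\ell_\nu\,w\cdot e_\nu$.

Apply the goodness of $P_2$ to these quotients. As in the previous proof, we obtain a basis $\{z^{e_\nu}g_{\nu i}\}$ of $A$, with each $g_{\nu i}$ a $G_2$-invariant, such that $T=\sum\deg g_{\nu i}$ satisfies
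$$S+T\le\omega(J)+c_2\ell. \tag{4}$$
We also need the following observation.

(∗) In any basis of $A$ whose members are written as $z^ev$ with $v\in\mathcal O_P$, the weights $w\cdot e$ sum to at most $S$.

Indeed, for each $\nu$, at most $\dim A_\nu$ members have $e=e_\mu$ with $\mu\ge\nu$. So (∗) follows by partial summation.

Now list the $g_{\nu i}$, with repetitions, as $g_1,\dots,g_\ell$ in order of nondecreasing degree. Put $B_j=\sum_{i\le j}\mathcal O_{P_1}g_i\subseteq A$. This module contains $j$ members of the basis above, so $\dim B_j\ge j$ and $B_\ell=A$. Writing $\ell_j'=\dim B_j/B_{j-1}$, partial summation gives
$$\sum_j\ell'_j\deg g_j\le T. \tag{5}$$

Each $B_j/B_{j-1}$ is a cyclic $\mathcal O_{P_1}$-module generated by $g_j$. The goodness of $P_1$ therefore gives bases $\{f_{ji}g_j\}$ and $\{z^{e_{ji}}g_j\}$ of $A$, with each $f_{ji}$ a $G_1$-invariant, such that
$$\sum\deg f_{ji}\le\sum w\cdot e_{ji}+c_1\ell\le S+c_1\ell .$$
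The last step uses (∗). The products $f_{ji}g_j$ are invariant under $G_1\times G_2$. By (5) and (4),
$$\delta(J)\le S+T+c_1\ell\le\omega(J)+(c_1+c_2)\ell. \qquad ∎$$

From now on, subgroups of $S_n$ act diagonally on $(\overline{\mathbb Q}^n)^r$, and $t_j$ denotes the common degree of the variables in the $j$th factor.

**Corollary 8.** *Let $s\geq1$ and $1\le m\le5\cdot3^{s-1}$. Given $t_1,\dots,t_s>0$, there are a constant $c$ and a point of $(\overline{\mathbb Q}^m)^s$ that is $\big(3m(t_1+\dots+t_s),c,N\big)$-good for $S_m$ for every $N$.*

*Proof.* If $s=1$, take a vector with distinct entries. Apply Lemma 6 with no $y$-variables, noting that $\kappa(m,m)=m(m+1)/2\le3m$.

If $s>1$, take the first vector to be a colouring with at most three classes, each of size at most $5\cdot3^{s-2}$. Its stabilizer is the product of the symmetric groups of the classes. Apply induction to each class, then Lemma 7, and finally Lemma 6. ∎

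## 5. From points to fields

Let $K/k$ have degree $n$, with $|\operatorname{Disc}K|\le X$ and $X\geq2$. Put $\alpha_1=1$. For $i=2,\dots,n$, choose $\alpha_i\in\mathcal O_K$ outside the $k$-span of $\alpha_1,\dots,\alpha_{i-1}$ with $\|\alpha_i\|$ minimal. Define $\lambda=\lambda(K,X)$ by $\|\alpha_i\|^d=X^{\lambda_i}$.

**Lemma 9.** *The vector $\lambda$ lies in*
$$\Lambda=\Big\{\lambda\in\mathbb R^n:\ 0=\lambda_1\le\dots\le\lambda_n\le\tfrac1n,\ \ \textstyle\sum_i\lambda_i\le\tfrac12\Big\}.$$

*Proof.* Let $\mu_1\le\dots\le\mu_{nd}$ be the successive minima of $\mathcal O_K$ for $\|\cdot\|$. The $k$-span of $\alpha_1,\dots,\alpha_{i-1}$ has dimension $(i-1)d$ over $\mathbb Q$, so $\|\alpha_i\|\le\mu_{(i-1)d+1}$. Minkowski's second theorem gives
$$\prod\|\alpha_i\|^d\le\prod\mu_j\le|\operatorname{Disc}K|^{1/2}.$$

For $\lambda_n$ we use the argument of [B+, Theorem 3.1]. Let $\xi:K\to k$ be the coefficient of $\alpha_n$. The bilinear form $\xi(xy)$ is nondegenerate. So there is a permutation $\sigma$ with $\xi(\alpha_i\alpha_{\sigma(i)})\ne0$ for every $i$. By minimality of $\alpha_n$, we have $\lambda_n\le\lambda_i+\lambda_{\sigma(i)}$. Summing over $i$ gives $n\lambda_n\le1$. ∎

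Number the $k$-embeddings of $K$ into $\overline{\mathbb Q}$, and use them to embed $K$ in $\overline{\mathbb Q}^n$. Let $V_b$ be the $\overline{\mathbb Q}$-span of the images of $\alpha_1,\dots,\alpha_b$. It has dimension $b$.

A *pattern* consists of a group $G\le S_n$ and pairs $(b_1,C_1),\dots,(b_r,C_r)$, with integers $1\le b_j\le n$ and real numbers $C_j>0$. Let $\mathcal F$ be a family of extensions of degree $n$, each with a numbering of its embeddings. We say that $\mathcal F$ *admits* the pattern if both of the following hold.

- For each $K\in\mathcal F$, the Galois action on the embeddings is through a subgroup of $G$.
- For all $t_1,\dots,t_r>0$ there is a $c$ such that, for every $K\in\mathcal F$ and every $N$, the space $V_{b_1}\times\dots\times V_{b_r}$ contains a $(\sum C_jt_j,c,N)$-good point for $G$.

The *exponent* of the pattern is the linear function
$$E(\lambda)=\sum_{j=1}^r\Big(C_j\lambda_{b_j}-\sum_{i\le b_j}(\lambda_{b_j}-\lambda_i)\Big).$$
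On $\Lambda$, a pair $(b,C)$ contributes at most $C\lambda_b$. A pair $(n,C)$ with $C\ge n$ contributes
$$(C-n)\lambda_n+\sum_i\lambda_i\le\frac Cn-\frac12. \tag{6}$$

**Proposition 10.** *Suppose that $\mathcal F$ admits a pattern whose exponent is at most $\theta$ on a subset $\Lambda'\subseteq\Lambda$. Then the number of $K\in\mathcal F$ with $|\operatorname{Disc}K|\le X$ and $\lambda(K,X)\in\Lambda'$ is $O(X^{\theta+\varepsilon})$.*

*Proof.* Let $\eta>0$. Divide $\Lambda'$ into finitely many pieces of diameter at most $\eta$ in the sup norm. Fix one piece and a point $\lambda^*$ in it. Put $t_j=\lambda^*_{b_j}+2\eta$ and $W=\sum C_jt_j$. Take $c$ from the definition of admitting a pattern. Then take $N$ from Proposition 5, with $\eta$ in place of $\varepsilon$.

By Lemma 4, the points that are not $(W,c,N)$-good are the common zeros of finitely many polynomials. Let $L\ge1$ be an integer at least twice as large as all their ordinary degrees. None of these choices depends on $K$ or $X$.

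Let $K\in\mathcal F$ have $\lambda=\lambda(K,X)$ in the chosen piece. Consider the points $P=(\beta_1,\dots,\beta_r)\in(\overline{\mathbb Q}^n)^r$ given by
$$\beta_j=\sum_{i\le b_j}a_{ij}\alpha_i,\qquad a_{ij}\in\mathcal O_k,\qquad\|a_{ij}\|\le L\,\frac{\|\alpha_{b_j}\|}{\|\alpha_i\|}.$$
They are admissible, and $\|\beta_j\|^d\le(nL)^dX^{\lambda_{b_j}}\le X^{t_j}$ for large $X$.

The number of choices for $a_{ij}$ is at least $L$, and is also $\gg X^{\lambda_{b_j}-\lambda_i}$. One of the polynomials above does not vanish identically on $\prod V_{b_j}$. By the Schwartz–Zippel lemma, it vanishes at no more than half of these points. Thus $K$ supplies
$$\gg X^{\sum_j\sum_{i\le b_j}(\lambda_{b_j}-\lambda_i)}$$
good admissible points.

A good point has trivial stabilizer in $G$, so its coordinates generate the normal closure of $K$ over $k$. It therefore comes from only $O_n(1)$ fields. By Proposition 5, there are $O(X^{W+\eta})$ such points in all.

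Hence the chosen piece accounts for $O(X^{E(\lambda^*)+O(\eta)})$ fields, where the constant in $O(\eta)$ depends only on the pattern. Take $\eta$ small. ∎

To use the spaces $V_b$ with $b<n$ we need one more fact. Call $B\subseteq\{1,\dots,n\}$ *independent for $V_b$* if the coordinate projection $V_b\to\overline{\mathbb Q}^B$ is surjective. Such a set has at most $b$ elements.

**Lemma 11.** *If $a$ is an integer with $ab\ge n$, then $\{1,\dots,n\}$ can be partitioned into at most $a$ sets that are independent for $V_b$.*

*Proof.* The independent sets form a matroid of rank $b$. The Galois group acts on it by automorphisms, transitively on the ground set. Let $B$ be a basis of the matroid and $S$ any subset of the ground set. The average of $|\sigma B\cap S|$ over the Galois group is $b|S|/n$. Hence $\operatorname{rank}S\ge b|S|/n\ge|S|/a$.

Edmonds' theorem [E] states that the ground set of a matroid can be partitioned into at most $a$ independent sets if and only if $|S|\le a\operatorname{rank}S$ for every subset $S$. The lemma follows. ∎

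## 6. Proofs of the theorems

### Proof of Theorem 2

Take a distinguishing colouring for $G$, and label its colours by distinct elements of $\prod_j\{1,\dots,a_j\}$. This gives vectors $P_1,\dots,P_r\in\overline{\mathbb Q}^n$ with trivial common stabilizer, where $P_j$ has at most $a_j$ distinct entries.

Apply Lemma 6 successively to $P_r,\dots,P_1$. At the step for $P_j$, the acting group is the stabilizer in $G$ of $P_1,\dots,P_{j-1}$. We have $\kappa(n,a)\le a_jn-1$ whenever $a\le a_j$. So the family of $G$-extensions admits the pattern with group $G$ and pairs $(n,a_jn-1)$.

By (6), its exponent is at most $\sum(a_j-\frac12)-r/n$ on $\Lambda$. Proposition 10, with $\varepsilon=r/n$, gives the main assertion.

The four consequences follow from known results on permutation groups.

1. Duyan, Halasi and Maróti [DHM, Theorem 1.2] proved that $D(G)\le48|G|^{1/n}$ for transitive $G$. Take all $a_j=2$ and $r=\lceil\log_2D(G)\rceil$, and note that $\frac32(1+\log_248)<10$.
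2. If $G$ is primitive and does not contain $A_n$, then $D(G)\le4$ [Se2, Do], and $D(G)=2$ when $n>32$ [Se2].
3. If $G$ is solvable, then $D(G)\le5$ [Se1]. Take $(a_1,a_2)=(2,3)$.
4. Under this hypothesis, Maróti [M] proved that $|G|\le(s!)^{(n-1)/(s-1)}$, which is at most $s^n$. Apply item 1. ∎

Since $D(G)\le n$ always, we already have $F_{k,n}(X)\ll X^{\frac32\lceil\log_2n\rceil}$. Theorem 1 improves the constant by drawing most of the integers $\beta_j$ from a smaller space $V_b$.

### Proof of Theorem 1

Suppose that $n\le10\cdot3^{h-1}$. For $0\le j<h$, put
$$b(j)=\Big\lceil\frac n{2\cdot3^j}\Big\rceil\le5\cdot3^{h-j-1}.$$

**Claim.** For each such $j$, the family of all extensions of degree $n$ admits the pattern with group $S_n$ and the following pairs: one pair $(n,2n)$, then $j$ pairs $(n,3n)$, then $h-j$ pairs $(b(j),3n)$.

Write $b=b(j)$ and $s=h-j$, and let $t$ be the sum of the degrees attached to the last $s$ factors. By Lemma 11, partition $\{1,\dots,n\}$ into at most $2\cdot3^j$ blocks $B$ that are independent for $V_b$.

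By Corollary 8 and Lemma 4, the $(3|B|t,c,N)$-good points for $\operatorname{Sym}(B)$ form a nonempty open subset of $(\overline{\mathbb Q}^B)^s$, for some $c$ independent of $N$. The projection $V_b^s\to(\overline{\mathbb Q}^B)^s$ is surjective, so the preimage of this subset is nonempty and open. Since $V_b^s$ is irreducible, some point $P''\in V_b^s$ lies in all these preimages. By Lemma 7, $P''$ is $(3nt,c',N)$-good for $\prod_B\operatorname{Sym}(B)$, for some $c'$.

Label the blocks by distinct elements of $\{1,2\}\times\{1,2,3\}^j$. This gives $j+1$ colourings whose common stabilizer is $\prod_B\operatorname{Sym}(B)$. Applying Lemma 6 to them in turn produces the required good point. There are finitely many partitions, so the final constant can be chosen independently of $K$, as well as of $N$. This proves the claim.

For $\lambda\in\Lambda$, put $\nu_j=2n\lambda_{b(j)}$. By (6), the exponent of the $j$th pattern is at most
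$$E_j=\tfrac32+\tfrac52j+\tfrac32(h-j)\nu_j .$$
We show that
$$\min_{0\le j<h}E_j\le3+\tfrac32h\qquad\text{for every }\lambda\in\Lambda. \tag{7}$$

The function $x\mapsto2n\lambda_{\lceil nx\rceil}$ on $(0,1]$ is nonnegative and nondecreasing, and its integral is at most $1$. Its value at $1/(2\cdot3^j)$ is $\nu_j$. Put $p_0=\frac12$ and $p_j=3^{-j}$ for $j\ge1$. Then
$$\sum_{j<h}p_j\nu_j\le1,\qquad\sum_{j<h}p_j=1-\frac1{2\cdot3^{h-1}}.$$
If (7) fails, then $\nu_j>1+\frac{1-2j/3}{h-j}$ for all $j<h$. It follows that
$$\Sigma_h:=\sum_{j<h}p_j\,\frac{1-2j/3}{h-j}<\frac1{2\cdot3^{h-1}}. \tag{8}$$
The values $\Sigma_1=\frac12$, $\Sigma_2=\frac{13}{36}$ and $\Sigma_3=\frac5{27}$ contradict (8). For $h\ge4$, use $\frac1h\le\frac1{h-j}\le\frac{j+1}h$ to get
$$\Sigma_h\ge\frac1h\Big(\frac12+\frac19-\sum_{j\ge2}\frac{(2j/3-1)(j+1)}{3^j}\Big)=\frac1h\Big(\frac{11}{18}-\frac{17}{36}\Big)=\frac5{36h}.$$
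This also contradicts (8), so (7) holds.

Applying Proposition 10 to each of the $h$ patterns now gives $F_{k,n}(X)\ll X^{3+3h/2+\varepsilon}$.

For $n\ge4$, take $h$ minimal. Then $10\cdot3^{h-2}<n$, so $h<\log_3n$, and the first bound of Theorem 1 follows. For $n\le3$ it follows from Theorem 2. ∎

### Proof of Theorem 3

Take $k=\mathbb Q$ and $n\geq 8$. Put
$$b=\lceil n/2\rceil,\qquad Q=\lfloor n^2/4\rfloor,\qquad S=2+3+\dots+n,\qquad s=\frac n{2\big((n-1)(n-2)+Q\big)}.$$
Thus $\theta_n=Ss$. We treat three classes of fields.

**Imprimitive fields.** The fields with a proper intermediate field number $O(X^{(n+4)/8})$, by Schmidt [Sc]; see [BSW2, §1]. This suffices, because $\theta_n\ge(n+2)/5\ge(n+4)/8$.

**Primitive fields with $\lambda_2\le s$.** Such a field is generated by $n\alpha_2-\operatorname{Tr}\alpha_2$, an algebraic integer of trace zero and size $O(X^s)$. There are $O(X^{Ss})$ possibilities for its minimal polynomial.

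**Fields with $\lambda_2\ge s$.** Lemma 11 partitions the embeddings into two sets that are independent for $V_b$. Their sizes must be $b$ and $n-b$. A general vector of $V_b$ has distinct entries within each set. By Lemmas 6 and 7, the family of all fields of degree $n$ admits the pattern with group $S_n$ and pairs $(n,2n-1)$ and $(b,C)$, where
$$C=\kappa(b,b)+\kappa(n-b,n-b)=S+1-Q .$$
Since $\lambda_1=0$, its exponent satisfies
$$E(\lambda)\le\tfrac12+(n-1)\lambda_n+(C-1)\lambda_b .$$

The assumption $\lambda_2\ge s$ gives
$$(\lambda_n-s)+(n-b)(\lambda_b-s)\le\sum_{i\ge2}(\lambda_i-s)\le\tfrac12-(n-1)s .$$
Also $C\le(n+1)^2/4\le(n-1)^2/2\le(n-1)(n-b)$. Therefore
$$\begin{aligned}E(\lambda)&\le\tfrac12+(n+C-2)s+(n-1)\big(\tfrac12-(n-1)s\big)\\&=Ss+\tfrac n2-\big((n-1)(n-2)+Q\big)s=\theta_n .\end{aligned}$$
Proposition 10 completes the count.

Finally, put $g=Q-2(n-1)$, which is at least $2$ for $n\ge8$. Then
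$$\frac{n+2}4-\theta_n=\frac{(n+2)g}{4\big(n(n-1)+g\big)}\ge\frac{n+2}{2(n^2-n+2)}>\frac1{2n-2}. \qquad ∎$$
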